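\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Quasi-isometries, acylindrical hyperbolicity and $C^*$-simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated group quasi-isometric to an acylindrically hyperbolic group has finite amenable radical, and is $C^*$-simple modulo this radical. This follows from a uniform expansion estimate for confined subgroups. We also prove that a finitely generated group with a Morse geodesic is virtually cyclic or has growth at least $\exp(n^{1-o(1)})$.
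\end{abstract}

\maketitle

\section{Introduction}

Kesten showed that random walks detect the amenable normal subgroups of a group $G$. For a symmetric generating measure, passing from $G$ to $G/N$ preserves the spectral radius exactly when $N$ is amenable \cite{Kes}. The largest amenable normal subgroup is called the \emph{amenable radical}. A stronger property than triviality of this radical is \emph{$C^*$-simplicity}, which means that the reduced $C^*$-algebra of $G$ is simple. Powers proved that non-abelian free groups have this property \cite{Pow}.

Negative curvature is the main source of further examples. Dahmani, Guirardel and Osin proved that an acylindrically hyperbolic group has a maximal finite normal subgroup, and that the quotient is $C^*$-simple \cite{DGO}. Choi, Gekhtman, Yang and Zheng studied the growth of confined subgroups in the presence of contracting elements \cite{CGYZ}, and Ding and Yang did so for word metrics on acylindrically hyperbolic groups \cite{DY}. All of these arguments use an isometric action of the group in question.

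Such an action does not pass through a quasi-isometry. Whether acylindrical hyperbolicity itself does is asked in \cite{DGO} and \cite[Question 2.20]{OsICM}. Independently of the answer, one wants to know which of its consequences are geometric. Goldsborough and Sisto \cite{GS}, and then Chawla, Choi, He and Rafi \cite{CCHR}, treated the central limit theorem under an additional divergence hypothesis. Goldsborough, Hagen, Petyt, Russell and Sisto treated spaces whose quasi-isometries descend to a hyperbolic space \cite{GHPRS}. Our main result needs no additional hypothesis.

Write $B(R)$ for the ball of radius $R$ about the identity in a word metric. Given a finite set $P\subset G\setminus\{1\}$, a subgroup is \emph{$P$-confined} if each of its conjugates meets $P$. It is \emph{confined} if this holds for some $P$. Non-trivial normal subgroups are confined.

\begin{theorem}\label{thm:main}
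Let $G$ be a finitely generated group that is quasi-isometric to a finitely generated acylindrically hyperbolic group.
\begin{enumerate}
\item The elements of $G$ with finite conjugacy class form a finite normal subgroup $K(G)$.
\item Suppose that $K(G)$ is trivial. Then there is $c>0$ with the following property. For each finite $P\subset G\setminus\{1\}$ there is $R_P$ such that
\[
\bigl|F\cdot(\Lambda\cap B(R))\bigr|\ \ge\ e^{cR}\,|F|
\]
for all $P$-confined subgroups $\Lambda$, all finite sets $F\subset G$ and all $R\ge R_P$.
\end{enumerate}
\end{theorem}

Note that the exponent $c$ depends on neither $P$ nor $\Lambda$.

\begin{corollary}\label{cor:main}
Let $G$ be a finitely generated group that is quasi-isometric to a finitely generated acylindrically hyperbolic group.
\begin{enumerate}
\item The amenable radical of $G$ is the finite group $K(G)$.
\item The group $G/K(G)$ is $C^*$-simple, and its reduced $C^*$-algebra has a unique tracial state.
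\item Let $\mu$ be a probability measure whose support generates $G$ as a semigroup. The action of $G$ on the Poisson boundary of $\mu$ has finite kernel. If $\mu$ is symmetric, then passing to the quotient by any infinite normal subgroup strictly increases the spectral radius.
\end{enumerate}
\end{corollary}

Finiteness of the amenable radical is not a quasi-isometry invariant in general. Le Boudec constructed simple groups quasi-isometric to wreath products of a finite group with a free group \cite{LB}. Nor does it follow from negative curvature at some scales, since there are elementary amenable groups, not virtually cyclic, with an asymptotic cone that is a tree \cite{OOS}.

Our second result assumes only a Morse geodesic. It concerns the growth hypothesis in the central limit theorem of \cite{CCHR}.

\begin{theorem}\label{thm:growth}
Let $G$ be a finitely generated group that is not virtually cyclic. If $G$ contains a bi-infinite Morse geodesic, then
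\[
\log|B(n)|\ge n^{1-o(1)}.
\]
If $G$ contains a superlinear-divergent bi-infinite quasi-geodesic in the sense of \cite{CCHR}, then $G$ has exponential growth.
\end{theorem}

Thus in the main theorem of \cite{CCHR} it is enough to assume that the group is not virtually cyclic.

Two natural statements are not proved here. We do not obtain a central limit theorem for all groups quasi-isometric to acylindrically hyperbolic groups. Our argument selects its paths according to the current position, which a random walk cannot do. We also do not decide whether a Morse geodesic always forces exponential growth.

\subsection*{Outline of the paper}
A quasi-isometry to an acylindrically hyperbolic group gives a Lipschitz map from $G$ to a hyperbolic space $X$. This map is not equivariant, so a word that makes progress in $X$ from one starting point may make none from another. We therefore use no ping-pong in $G$. In Section~\ref{sec:slow} we study \emph{tracks}, which are paths in $G$ that advance steadily in $X$. A short path can undo this progress only by coming close to the track in $G$. In Section~\ref{sec:align} we construct exponentially many tracks from each point, all directed away from one fixed basepoint of $X$.

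In Section~\ref{sec:exp} we apply to each track an element of $\Lambda$ that barely moves its far end. A similar use of confining elements appears in \cite{CGYZ}. We have no control on the image in $X$ of the translated track. Nevertheless, the element can be chosen so that the translate does not undo the first quarter of the track. Because all tracks point away from the same basepoint, the resulting map has small fibres. Theorem~\ref{thm:growth} is proved in Appendix~\ref{app}.

\section{Slow crossing}\label{sec:slow}

Throughout Sections~\ref{sec:slow}--\ref{sec:exp}, $G$ is a finitely generated group with word metric $d$, and $|g|=d(1,g)$. We fix a quasi-isometry $f\colon G\to H$ to a finitely generated acylindrically hyperbolic group, and a quasi-inverse $\bar f$.

The group $H$ acts non-elementarily and acylindrically on a geodesic hyperbolic space $X$. Acylindricity means that for every $\epsilon$ there are $r$ and $N$ such that, for any two points at distance at least $r$, at most $N$ elements move both by at most $\epsilon$. We write $(x|y)_w$ for the Gromov product and fix $\delta\ge1$ such that
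\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta\qquad(x,y,z,w\in X).
\end{equation}
Recall that $d_X(w,[x,y])\le (x|y)_w+2\delta$ for every geodesic $[x,y]$.

Fix $o\in X$ and put $\Phi(x)=f(x)o$. There are $L_0\ge1$ and $E\ge 0$ with
\[
d_X(\Phi x,\Phi y)\le L_0\,d(x,y),\qquad d_X(\Phi(\bar fh),ho)\le E
\qquad(x,y\in G,\ h\in H).
\]
A \emph{height function based at} $\eta\in X$ is a function on $G$ of the form
\[
p(x)=(\Phi x\,|\,\xi)_\eta,\qquad \xi\in X.
\]
It is $L_0$-Lipschitz and takes values in $[0,d_X(\eta,\xi)]$.

Let $\sigma$ be a unit speed geodesic from $\eta$ to $\xi$. For $U,V\in X$ we have
\begin{equation}\label{eq:cross}
(U|\xi)_\eta\le s<(V|\xi)_\eta-2\delta
\quad\Longrightarrow\quad d_X(\sigma(s),[U,V])\le4\delta .
\end{equation}
Indeed, put $m=\sigma(s)$. Every $W\in X$ satisfies $(W|\xi)_m=(W|\xi)_\eta-(W|m)_\eta$. This gives $(V|\xi)_m>2\delta$ and, by \eqref{eq:hyp}, $(U|\xi)_m\le\delta$. A second use of \eqref{eq:hyp} gives $(U|V)_m\le2\delta$.

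The next three lemmas are forms of the divergence estimates of Sisto \cite{Sis} and Mathieu--Sisto \cite{MS}. We prove them to show that no equivariance of $\Phi$ is needed.

\begin{lem}\label{lem:window}
There is $D>0$ such that for each $M$ there is $R(M)$ with the following property. Let $p$ be a height function, let $a$ be real, and let $x,x',y,y'\in G$ satisfy
\[
d(x,x'),\,d(y,y')\le M,\qquad p(x),\,p(y)\le a,\qquad p(x'),\,p(y')\ge a+D.
\]
Then $d(x,y)\le R(M)$.
\end{lem}

\begin{proof}
Let $r$ be given by acylindricity for $\epsilon=16\delta+4$, and put $D=r+11\delta+2$. Suppose that for some $M$ there is a sequence of such configurations with $d(x_n,y_n)\to\infty$. Put $h_n=f(x_n)$ and $k_n=f(y_n)$. After passing to a subsequence, the elements $u=h_n^{-1}f(x_n')$ and $v=k_n^{-1}f(y_n')$ are independent of $n$, and the elements $g_n=h_n^{-1}k_n$ are distinct.

Fix geodesics $[o,uo]$ and $[o,vo]$. Let $\sigma_n$ be a geodesic associated with the $n$-th height function. By \eqref{eq:cross}, the points
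\[
U_n=\sigma_n(a_n),\qquad V_n=\sigma_n(a_n+D-3\delta)
\]
lie within $4\delta$ of both $h_n[o,uo]$ and $k_n[o,vo]$. Geodesic segments are compact. So, along a further subsequence, the four points $h_n^{-1}U_n$, $h_n^{-1}V_n$, $k_n^{-1}U_n$, $k_n^{-1}V_n$ lie within $4\delta+1$ of fixed points $U,V,U',V'$ respectively. Then
\[
d_X(U,V)\ge r,\qquad d_X(g_nU',U)\le8\delta+2,\qquad d_X(g_nV',V)\le 8\delta+2.
\]
The infinitely many elements $g_ng_1^{-1}$ therefore move both $U$ and $V$ by at most $\epsilon$. This contradicts acylindricity.
\end{proof}

From now on $D$ is this constant, and $D'=D+2\delta+1$.

\begin{definition}
An \emph{$L$-track of length $n$} is a sequence $\alpha(0),\dots,\alpha(n)$ in $G$, together with a height function $p$, such that for $0\le i<n$
\[
d(\alpha(i),\alpha(i+1))\le L,\qquad p(\alpha(i+1))\ge p(\alpha(i))+D'.
\]
\end{definition}

\begin{lem}\label{lem:traverse}
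For all $L,Q\ge1$ there is $R_1=R_1(L,Q)$ such that the following holds. Let $(\alpha,p)$ be an $L$-track and let $i<j$. Let $\beta$ be an edge path in the Cayley graph of length at most $Q(j-i)$, which starts at height at most $p(\alpha(i))$ and ends at height at least $p(\alpha(j))$. Then some vertex of $\beta$ lies within $R_1$ of $\alpha([i,j])$.
\end{lem}

\begin{proof}
For $i\le t<j$, let $b_t$ be the last vertex of $\beta$ of height at most $p(\alpha(t))$. Let $b_t'$ be the first later vertex of height at least $p(\alpha(t+1))$. The vertices strictly between them have heights in the open interval $(p(\alpha(t)),p(\alpha(t+1)))$. These intervals are disjoint, so for some $t$ there are at most $Q$ such vertices. For this $t$ we have $d(b_t,b_t')\le Q+1$. Apply Lemma~\ref{lem:window} to the pairs $(b_t,b_t')$ and $(\alpha(t),\alpha(t+1))$.
\end{proof}

In the next lemma it is essential that the conclusion does not depend on $r$.

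\begin{lem}\label{lem:bottle}
For each $L\ge1$ there is $K_1$ such that the following holds. Let $\alpha$ be an $L$-track, let $r\ge0$, and let $i<t<j$ be indices with
\[
t-i,\ j-t\ \ge\ K_1(r+1).
\]
Then every geodesic $\beta$ from a vertex within $r$ of $\alpha(i)$ to a vertex within $r$ of $\alpha(j)$ has a vertex within $K_1$ of $\alpha(t)$.
\end{lem}

\begin{proof}
Put
\[
R_1=R_1(L,3L+3),\qquad \ell_0=12L_0(R_1+1),\qquad K_1=R_1+(L+1)\ell_0 .
\]
Let $b$ be the last vertex of $\beta$ that is initial or lies within $R_1$ of $\alpha([i,t])$. Let $b'$ be the first vertex from $b$ onwards that is terminal or lies within $R_1$ of $\alpha([t,j])$. Choose $i'\in[i,t]$ with $d(b,\alpha(i'))\le R_1$ if possible, and otherwise take $i'=i$. Choose $j'\in[t,j]$ for $b'$ in the same way, with default value $j$.

Put $\ell=j'-i'$ and $e=R_1+\ell/K_1$. If a default value is used, then $r\le\ell/K_1$. So in all cases
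\[
d(b,\alpha(i'))\le e,\qquad d(b',\alpha(j'))\le e.
\]

Suppose that $\ell\ge\ell_0$. Then $L_0(e+1)\le\ell/4$. With $m=\lceil\ell/4\rceil$ we have $\ell-2m\ge\ell/3$. Each step of $\alpha$ raises the height by at least $1$, so
\[
p(b)+L_0\le p(\alpha(i'+m))<p(\alpha(j'-m))\le p(b')-L_0 .
\]
Hence the part of $\beta$ strictly between $b$ and $b'$ is non-empty. It starts at height at most $p(\alpha(i'+m))$ and ends at height at least $p(\alpha(j'-m))$. Its length is at most
\[
d(b,b')\le L\ell+2e\le(3L+3)(\ell-2m).
\]
By Lemma~\ref{lem:traverse} it comes within $R_1$ of $\alpha([i,j])$, contrary to the choice of $b$ and $b'$. Therefore $\ell<\ell_0$, and $d(b,\alpha(t))\le e+L\ell\le K_1$.
\end{proof}

\section{Alignment}\label{sec:align}

In this section we construct tracks and prove the first part of Theorem~\ref{thm:main}.

The group $H$ contains three independent loxodromic elements \cite[Theorem 1.1]{Os}. Taking powers, we find a constant $C\ge0$ such that for every $\Delta$ there are $s_1,s_2,s_3\in H$ with
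\begin{equation}\label{eq:schottky}
d_X(o,s_io)\ge\Delta,\qquad (s_i^{-1}o|s_jo)_o\le C\ \text{ for all }i,j,\qquad (s_io|s_jo)_o\le C\ \text{ for }i\ne j.
\end{equation}
We put $C'=C+3\delta$ and fix such elements for
\[
\Delta=10C'+2E+D'.
\]
The following is the usual estimate for chains in a hyperbolic space; compare \cite{Gou}.

\begin{lem}\label{lem:chain}
Let $\eta,x_0,\dots,x_n\in X$, and write $\|x\|=d_X(\eta,x)$. Suppose that $d_X(x_j,x_{j+1})\ge\Delta$ for $0\le j<n$, that $(\eta|x_1)_{x_0}\le C+\delta$, and that $(x_{j-1}|x_{j+1})_{x_j}\le C$ for $0<j<n$. Then
\[
\|x_{j+1}\|\ge\|x_j\|+\Delta-2C',\qquad \|x_j\|-C'\le(x_j|x_n)_\eta\le\|x_j\|.
\]
\end{lem}

\begin{proof}
We show by induction that $(\eta|x_{j+1})_{x_j}\le C+\delta$. If this holds for $j-1$, then
\[
(\eta|x_{j-1})_{x_j}=d_X(x_{j-1},x_j)-(\eta|x_j)_{x_{j-1}}>C+\delta .
\]
Since $(x_{j-1}|x_{j+1})_{x_j}\le C$, the claim for $j$ follows from \eqref{eq:hyp}. This gives the first inequality, and also $(x_j|x_{j+1})_\eta\ge\|x_j\|-C-\delta$. The lower bound for $(x_j|x_n)_\eta$ now follows from \eqref{eq:hyp} by downward induction on $j$. The upper bound is the triangle inequality.
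\end{proof}

In this situation, suppose that $\alpha(j)\in G$ satisfies $d_X(\Phi\alpha(j),x_j)\le E$ for each $j$. For the height function $p=(\Phi(\cdot)|x_n)_\eta$ we obtain
\begin{equation}\label{eq:heights}
\|x_j\|-C'-E\le p(\alpha(j))\le\|x_j\|+E .
\end{equation}
In particular $p(\alpha(j+1))-p(\alpha(j))\ge\Delta-3C'-2E\ge D'$.

\begin{prop}\label{prop:tracks}
There is $L\ge L_0$ such that the following hold.
\begin{enumerate}
\item For each $y\in G$ and $k\ge1$ there is a family $\mathcal A_k(y)$ of $3^{k-1}$ $L$-tracks $(\alpha,p_\alpha)$ of length $4k$. They all start at $y$, and all their height functions are based at $o$. Every $z\in G$ satisfies
\begin{equation}\label{eq:deep}
p_\alpha(z)\ge p_\alpha(\alpha(k))
\end{equation}
for at most one member of the family.
\item For each $n\ge1$ there are $v_1,v_2,v_3\in G$ such that any two of them are joined by an $L$-track of length $2n$ with midpoint $1$.
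\end{enumerate}
\end{prop}

\begin{proof}
Given $y\in G$ and a word $s_{i_1}\cdots s_{i_n}$, put
\[
h_j=f(y)s_{i_1}\cdots s_{i_j},\qquad x_j=h_jo,\qquad \alpha(0)=y,\qquad \alpha(j)=\bar f(h_j)\quad(j\ge1).
\]
There is $L\ge L_0$, independent of $y$ and of the word, that bounds all distances $d(\alpha(j),\alpha(j+1))$.

(1) By \eqref{eq:hyp} and \eqref{eq:schottky}, at most one $i$ satisfies $(f(y)^{-1}o|s_io)_o>C+\delta$. Fix $i_1$ for which this inequality fails. Choose $i_2,\dots,i_k$ freely, and put $i_j=1$ for $k<j\le4k$. Lemma~\ref{lem:chain} applies with $\eta=o$, so by \eqref{eq:heights} each of these $3^{k-1}$ words gives a track.

Consider two of the words, and suppose that they first differ in position $j+1\le k$. We use primes for the second word. Since $(x_{j+1}|x'_{j+1})_{x_j}\le C$, the triangle inequality gives
\begin{equation}\label{eq:split}
(x_{j+1}|x_{j+1}')_o\le\|x_j\|+C .
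\end{equation}
Suppose that $z$ satisfies \eqref{eq:deep} for both tracks. By Lemma~\ref{lem:chain} and \eqref{eq:heights}, consecutive terms of
\[
x_{j+1},\quad x_{4k},\quad \Phi z,\quad x'_{4k},\quad x'_{j+1}
\]
have Gromov product at $o$ at least $\|x_j\|+\Delta-3C'-E\ge\|x_j\|+7C'$. By \eqref{eq:hyp}, the first and last terms then have product at least $\|x_j\|+7C'-2\delta$. This contradicts \eqref{eq:split}.

(2) Take $y=1$ and the three words $s_i^n$, and let $v_i$ be the three endpoints. For $i\ne j$, follow the $i$-th sequence backwards and then the $j$-th sequence forwards. By \eqref{eq:schottky}, Lemma~\ref{lem:chain} applies with $\eta$ equal to the first point.
\end{proof}

We fix this $L$, call an $L$-track simply a \emph{track}, and let $K_1$ be the constant of Lemma~\ref{lem:bottle}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The elements with finite conjugacy class form a normal subgroup in any group. Let $g$ be such an element, and let $r$ bound the lengths of its conjugates. Then $d(x,g^{-1}x)\le r$ for all $x\in G$.

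Take $n\ge K_1(r+1)$ and points $v_1,v_2,v_3$ as in Proposition~\ref{prop:tracks}(2). Let $\gamma_{ij}$ be a geodesic from $v_i$ to $v_j$. By Lemma~\ref{lem:bottle}, both $\gamma_{ij}$ and $g^{-1}\gamma_{ij}$ pass within $K_1$ of $1$. So $\gamma_{ij}$ passes within $K_1$ of both $1$ and $g$.

Put $e_i=d(g,v_i)-d(1,v_i)$. It follows that $|e_i+e_j|\le2K_1$ for $i\ne j$, and hence $|e_1|\le3K_1$. The points of $\gamma_{12}$ nearest to $1$ and to $g$ thus have distances from $v_1$ that differ by at most $5K_1$. Therefore $|g|\le7K_1$.
\end{proof}

\section{Expansion}\label{sec:exp}

\subsection{Counting}
In this subsection we assume that $K(G)$ is trivial, so the centralizer of every non-trivial element has infinite index. We fix a finite set $P\subset G\setminus\{1\}$ and let $\rho$ bound the lengths of its elements. Conjugates of $P$-confined subgroups are $P$-confined.

The first lemma provides many elements of a confined subgroup near any given point. Its constant $\ell$ depends on their number, whereas the displacement $\rho$ does not.

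\begin{lem}\label{lem:many}
For each $m$ there is $\ell$ such that the following holds. For every $P$-confined subgroup $\Lambda$ and every $x\in G$, there are distinct elements $g_1,\dots,g_m\in\Lambda$ and points $u_1,\dots,u_m\in G$ with
\[
d(x,u_i)\le\ell,\qquad d(u_i,g_iu_i)\le\rho .
\]
\end{lem}

\begin{proof}
For $a\in P$ and $b\in G$, the set $\{w:waw^{-1}=b\}$ is empty or a coset of the centralizer of $a$. A group is not a finite union of cosets of subgroups of infinite index \cite{Neu}. We can therefore choose $w_1,\dots,w_m$ successively so that the sets $w_iPw_i^{-1}$ are pairwise disjoint.

Put $\ell=\max_i|w_i|$ and $u_i=xw_i$. Choose $a_i\in P\cap u_i^{-1}\Lambda u_i$, and let $g_i=u_ia_iu_i^{-1}$. These elements are distinct because $x^{-1}g_ix\in w_iPw_i^{-1}$.
\end{proof}

The following is the main step.

\begin{prop}\label{prop:key}
There is $k_0=k_0(P)$ such that the following holds for $k\ge k_0$. Let $(\alpha,p)$ be a track of length $4k$ starting at $y$, and let $\Lambda$ be $P$-confined. Then there is $g\in\Lambda$ with
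\[
d(y,gy)\le9Lk,\qquad p(gy)\ge p(\alpha(k)).
\]
\end{prop}

\begin{proof}
Put $m=|B(4K_1+\rho)|+1$, and let $\ell$ be given by Lemma~\ref{lem:many}. Put
\[
r=R_1(L,5L)+\ell+\rho,\qquad k_0=\lceil (K_1+2L_0)(r+1)\rceil.
\]
Apply Lemma~\ref{lem:many} at $x=\alpha(4k)$, and let $(g,u)$ be any of the $m$ pairs obtained. Let $\gamma$ be a geodesic from $y$ to $u$. Its length is at most $4Lk+\ell\le 5Lk$, and
\[
d(y,gy)\le2(4Lk+\ell)+\rho\le9Lk .
\]
We claim that
\begin{equation}\label{eq:claim}
p(gy)<p(\alpha(k))\quad\Longrightarrow\quad d(w,gw)\le4K_1+\rho,\qquad\text{where }w=\alpha(3k).
\end{equation}
At most $m-1$ elements $g\in G$ satisfy the inequality on the right. So the claim proves the proposition.

Suppose that $p(gy)<p(\alpha(k))$. The geodesic $g\gamma$ runs from $gy$ to $gu$. Since $d(gu,x)\le\ell+\rho$, we have
\[
p(gu)\ge p(x)-L_0(\ell+\rho)\ge p(\alpha(2k)).
\]
By Lemma~\ref{lem:traverse}, some vertex of $g\gamma$ lies within $r$ of $\alpha(i)$ for some $i\in[k,2k]$. Apply Lemma~\ref{lem:bottle} with $t=3k$ and $j=4k$ to the part of $g\gamma$ from this vertex to $gu$. Apply it also to $\gamma$, with initial index $0$. We obtain vertices $b_1,b_2$ of $\gamma$ with
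\[
d(gb_1,w)\le K_1,\qquad d(b_2,w)\le K_1 .
\]
Now $d(u,b_1)=d(gu,gb_1)$ differs from $d(u,w)$ by at most $K_1+\rho$, and $d(u,b_2)$ differs from it by at most $K_1$. Both vertices lie on a geodesic ending at $u$, so $d(b_1,b_2)\le2K_1+\rho$. Hence
\[
d(gw,w)\le d(gw,gb_2)+d(gb_2,gb_1)+d(gb_1,w)\le4K_1+\rho,
\]
which is \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $\Lambda$ be $P$-confined, let $F\subset G$ be finite, and let $k\ge k_0$. For $y\in F$ and $\alpha\in\mathcal A_k(y)$, apply Proposition~\ref{prop:key} to $\alpha$ and the subgroup $y\Lambda y^{-1}$. Denote the resulting point $gy$ by $z(y,\alpha)$. Since $gy=y\cdot y^{-1}gy$, we have
\[
z(y,\alpha)\in y\cdot(\Lambda\cap B(9Lk)).
\]
There are $3^{k-1}|F|$ pairs $(y,\alpha)$. We bound the number of pairs that give a fixed point $z$.

By Proposition~\ref{prop:tracks}(1), the points $z$ and $y$ determine $\alpha$. To count the possible $y$, consider the height function
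\[
q=(\Phi(\cdot)\,|\,\Phi z)_o,
\]
which depends only on $z$. Let $z(y,\alpha)=z$ and write $p=p_\alpha$. Both $p$ and $q$ are based at $o$, and
\[
p(z)\ge p(\alpha(1))\ge p(y)+D'.
\]
By \eqref{eq:hyp},
\[
q(\alpha(1))\ge\min\{p(\alpha(1)),p(z)\}-\delta,\qquad p(y)\ge\min\{q(y),p(z)\}-\delta .
\]
The first inequality gives $q(\alpha(1))\ge p(y)+D'-\delta$, and the second gives $q(y)\le p(y)+\delta$. Thus, with $a=\lceil q(y)\rceil$,
\[
q(y)\le a,\qquad q(\alpha(1))\ge a+D,\qquad d(y,\alpha(1))\le L .
\]
By Lemma~\ref{lem:window}, any two points $y$ with the same value of $a$ lie within $R(L)$ of each other. Moreover $0\le q(z)-q(y)\le9L^2k$, so $a$ takes at most $9L^2k+2$ values. We conclude that
\[
\bigl|F\cdot(\Lambda\cap B(9Lk))\bigr|\ \ge\ \frac{3^{k-1}}{(9L^2k+2)\,|B(R(L))|}\;|F| .
\]
For large $k$ the right side is at least $2^k|F|$. Taking $k=\lfloor R/9L\rfloor$ proves the theorem with $c=1/(18L)$.
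\end{proof}

\subsection{Random walks and $C^*$-simplicity}
We now deduce Corollary~\ref{cor:main}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The group $\bar G=G/K(G)$ is quasi-isometric to $G$. An element of $G$ whose image in $\bar G$ has finite conjugacy class has finite conjugacy class itself, so $K(\bar G)$ is trivial.

Let $\Lambda\le\bar G$ be confined. By Theorem~\ref{thm:main}(2), there is a finite set $\Sigma\subset\Lambda$ with $|F\Sigma|\ge2|F|$ for all finite $F\subset\Lambda$. By F{\o}lner's criterion, $\Lambda$ is not amenable. In particular $\bar G$ has no non-trivial amenable normal subgroup, which gives (1).

Kennedy proved that a discrete group is $C^*$-simple if and only if it has no amenable confined subgroup \cite{Ken}; he calls such subgroups residually normal. The reduced $C^*$-algebra has a unique tracial state if and only if the amenable radical is trivial \cite{BKKO}. This gives (2).

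The action on the Poisson boundary is amenable \cite{Zim}, so its kernel is an amenable normal subgroup. By (1) it is finite. Also by (1), every infinite normal subgroup is non-amenable, so the last assertion is Kesten's theorem \cite{Kes}.
\end{proof}

\appendix
\section{Growth of groups with a Morse geodesic}\label{app}

In this appendix $G$ is any finitely generated group that is not virtually cyclic, and $\gamma\colon\Z\to G$ is a geodesic with $\gamma(0)=1$.

\begin{definition}
Let $\theta$ be a non-decreasing function with values in $[1,\infty)$. We say that $\gamma$ has \emph{gauge} $\theta$ if there are constants $A,K\ge1$ and a map $\pi\colon G\to\Z$ such that:
\begin{enumerate}
\item $|\pi(x)-t|\le A\,(d(x,\gamma(t))+1)$ for all $x\in G$ and $t\in\Z$;
\item if $x$ and $y$ lie within $r$ of $\gamma$ and $\pi(x)+\theta(r)\le t\le\pi(y)-\theta(r)$, then every geodesic between $x$ and $y$ has a vertex within $K$ of $\gamma(t)$.
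\end{enumerate}
\end{definition}

A Morse geodesic has a sublinear gauge. To see this, let $\pi$ be the parameter of a closest point. By \cite[Theorems 1.4 and 7.1]{ACGH}, there are an integer $C_0$ and a non-decreasing sublinear function $\rho_0$ with the following property. A geodesic that stays at distance at least $C_0$ from $\gamma$, and has endpoints within $r$ of $\gamma$, has projection of diameter at most $\rho_0(r)$. Put $\theta(r)=\rho_0(r+C_0)+1$. A geodesic as in (2) must then come within $C_0$ of $\gamma$. Its first and last such vertices project to opposite sides of $t$. Between them it stays uniformly close to $\gamma$, by the Morse property, and so it passes uniformly close to $\gamma(t)$.

A superlinear-divergent quasi-geodesic lies at finite Hausdorff distance from a superlinear-divergent geodesic \cite[Corollary 2.9]{CCHR}. By \cite[Lemma 2.6 and Corollary 2.8]{CCHR}, such a geodesic has a gauge $\theta(r)=O(\log(r+2))$. Theorem~\ref{thm:growth} is therefore contained in the next proposition. Its proof uses concatenation through a connecting segment, as in \cite{DPPS} and \cite{Yang}, except that the length of the segment now depends on the scale.

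\begin{prop}\label{prop:growth}
If $\gamma$ has a sublinear gauge $\theta$, then $\log|B(n)|\ge n^{1-o(1)}$. If moreover $\sum_j\theta(2^j)/2^j<\infty$, then $G$ has exponential growth.
\end{prop}

\begin{proof}
\emph{Step 1: the growth is superpolynomial.}
Let $g$ have finite conjugacy class. The endpoints of $g^{-1}\gamma([-n,n])$ stay at bounded distance from $\gamma(\pm n)$. So for large $n$ this geodesic passes within $K$ of $1$, which means that $g$ lies within $K$ of $\gamma$. Hence $B(n)$ contains $O(n)$ elements with finite conjugacy class.

Suppose that $G$ had a nilpotent subgroup of finite index, which we may take torsion-free. Its centre would contain either $\Z^2$ or an element $z\neq1$ with $|z^m|=O(\sqrt m)$. Both contradict the bound just proved. By Gromov's theorem, in the form of van den Dries and Wilkie \cite{Gro,vdDW},
\begin{equation}\label{eq:superpoly}
\log|B(r)|/\log r\to\infty .
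\end{equation}

\emph{Step 2: linking words.}
Put $T=T(r)=\lceil100\,\theta(3r)\rceil+T_0$, where the integer $T_0\ge100(A+K)$ is a large constant. We consider only $r$ so large that $5T\le r$. By \eqref{eq:superpoly}, if $T_0$ is large enough there is a set
\[
Q\subset B(T/100A),\qquad 1\in Q,\qquad |Q|=T\,|B(3K)|+1 .
\]
We claim that for all $y\in B(r)$, $t\in\Z$ and $\varepsilon=\pm1$ there is $q\in Q$ with
\begin{equation}\label{eq:link}
\varepsilon\bigl(\pi(\gamma(t)qy)-t\bigr)<T .
\end{equation}
After translating and reparametrizing $\gamma$, we may take $t=0$ and $\varepsilon=1$. We may also assume that $\pi(y)\ge T$, since otherwise $q=1$ works. Let $q\in Q$ satisfy $\pi(qy)\ge T$, let $\beta$ be a geodesic from $1$ to $qy$, and put $m=\lfloor T/2\rfloor$.

The geodesic $q^{-1}\beta$ joins $q^{-1}$ to $y$, and $\pi(q^{-1})\le T/50$. So it passes within $K$ of $\gamma(m)$. That is, some vertex $b$ of $\beta$ lies within $K$ of $q\gamma(m)$. The integer $j=|b|$ lies in $[T/4,3T/4]$, so $\beta$ also has a vertex $b'$ within $K$ of $\gamma(j)$. Comparing distances from $1$ gives $d(b,b')\le K$. Thus
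\[
q\in\gamma(j)\,B(3K)\,\gamma(m)^{-1}\qquad\text{for some }1\le j\le T.
\]
There are fewer than $|Q|$ such elements $q$, and \eqref{eq:link} follows.

\emph{Step 3: concatenation.}
Given $x,y\in B(r)$, use \eqref{eq:link} to choose $q,q'\in Q$ such that the points
\[
U=qx^{-1},\qquad V=\gamma(4T)q'y
\]
satisfy $\pi(U)<T$ and $\pi(V)>3T$. Every geodesic from $U$ to $V$ passes within $K$ of $\gamma(2T)$. The element
\[
g=U^{-1}V=xq^{-1}\gamma(4T)q'y
\]
has length at most $2r+5T$, and every geodesic from $1$ to $g$ passes within $K$ of $v=xq^{-1}\gamma(2T)$. So, given $g$, there are at most $(3r+1)|B(K)|$ possibilities for $v$. The elements $g,v,q,q'$ determine $x$ and $y$. Since $|Q|=O(r)$, for large $r$ we obtain
\[
|B(r)|^2\le r^4\,|B(2r+5T(r))| .
\]

Put $\psi(r)=\log|B(r)|-6\log r$. The last inequality gives $\psi(2r+5T(r))\ge2\psi(r)$ for large $r$. By \eqref{eq:superpoly} we can choose a large $r_0$ with $\psi(r_0)\ge1$. Define $r_{j+1}=2r_j+5T(r_j)$. Then
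\[
\log|B(r_j)|\ge2^j,\qquad r_j=2^jr_0\prod_{i<j}\Bigl(1+\frac{5T(r_i)}{2r_i}\Bigr).
\]
If $\theta$ is sublinear, then $r_j=2^{(1+o(1))j}$, and the first assertion follows. Each interval $[2^s,2^{s+1})$ contains at most one $r_i$. So if $\sum_j\theta(2^j)/2^j$ converges, the product is bounded and the growth is exponential.
\end{proof}

\end{document}
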